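\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm, totalheight=25cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\partial}
\def\eps{\epsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\Si{\Sigma}
\def\la{\lambda}
\def\La{\Lambda}
\def\II{\mathrm{II}}
\def\<{\langle}
\def\>{\rangle}

\title{A note on the Burnside problem for Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct infinite finitely generated torsion groups acting properly and isometrically on finite-dimensional Hadamard manifolds of curvature at most $-1$.
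\end{abstract}

By Schur's theorem, a finitely generated torsion group of isometries of a symmetric space of noncompact type is finite. The Burnside problem of nonpositive curvature asks whether finitely generated torsion groups must have fixed points in other finite-dimensional CAT(0) spaces; see \cite[Conjecture 1.5]{NOP} for complexes and \cite{IK,HIJKW} for general spaces. We show that the answer is negative already for smooth Hadamard manifolds.

\begin{thm}\label{thm:main}
For every odd prime $p$ and every $n\ge 7$ there is an $n$-dimensional Hadamard manifold $H$ with $K\le -1$ such that $\Isom(H)$ contains an infinite discrete $2$-generated $p$-group.
\end{thm}

Here is an outline. As in Gromov's approach to torsion groups \cite{G}, we kill a high power of one element after another. To kill $\ga^m$, we attach a narrowing ``fin'' along the closed geodesic $\ga$ and close it with a cone point of order $m$. The closing takes place in a warped product, as in the cusp closing of \cite{K}. Doing this directly in a smooth manifold would cost one dimension at each step. We therefore work with certain $3$-dimensional branched spaces. Their class is closed under attaching fins (Sections \ref{sec:generic} and \ref{sec:fin}), and each of them thickens to a negatively curved $6$-orbifold (Section \ref{sec:thick}). These thickenings become the successive cross-sections of one infinitely long cusp of a $7$-orbifold (Section \ref{sec:tele}).

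\medskip
The closest earlier result is due to Kapovich \cite{K}: answering a question of Margulis, he found finitely generated discrete isometry groups of pinched Hadamard manifolds with unbounded torsion. In the opposite direction, a finitely generated torsion group fixes a point in every finite-dimensional complete CAT(0) space if it has subexponential growth \cite{IK}, or is amenable, or has bounded exponent \cite{HIJKW}; see also \cite{S}. It also fixes a point in every geodesically complete visibility space of bounded geometry \cite{HIJKW}. Thus our groups have unbounded exponent and $H$ has no lower curvature bound. Theorem \ref{thm:main} fails for $n\le 3$, where Selberg's Lemma holds (see \cite{K}). We do not treat the dimensions $4,5,6$.

\section{Changing negatively curved metrics}

Our orbifolds are locally quotients by rotations of odd order about subspaces of codimension $2$. A {\em block} is a compact connected Riemannian orbifold with $K<0$ and strictly convex boundary. The letters $c,C$ denote positive constants, and $\odot$ is the symmetrized product. We often use the inequality $|d\chi|^2\le C\chi$ for cutoff functions $\chi\ge0$.

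For $\tilde g=e^{2f}g$, a plane $\Pi$ and a function $\beta$, we have
\begin{equation}\label{eq:conf}
\begin{aligned}
e^{2f}\tilde K(\Pi)&=K(\Pi)-\tr_\Pi\Hess f-|df|^2+|df|_\Pi^2,\\
\widetilde{\Hess}\,\beta&=\Hess\beta-2\,df\odot d\beta+\<df,d\beta\>g.
\end{aligned}
\end{equation}
For a metric $A^2dt^2+h_t$, the slices have second fundamental form $S=\D_th/2A$. The curvature has the {\em Gauss, Codazzi} and {\em mixed} parts
\begin{equation}\label{eq:slice}
K_h-\det S,\qquad d^\nabla S,\qquad -A^{-1}\Hess_hA-A^{-1}\D_tS+S^2 .
\end{equation}
On a plane making angle $\theta$ with the slice they contribute with weights $\cos^2\theta$, $2\sin\theta\cos\theta$ and $\sin^2\theta$. So $K<0$ if the first and last are negative and their product exceeds the square of the second.

Suppose that metrics $g_\alpha$ are $\eps$-close in $C^1$ and that a partition of unity $\chi_\alpha$ is bounded in $C^2$, both with respect to one of the $g_\alpha$. In normal coordinates for that metric one sees that the curvature tensors satisfy
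\begin{equation}\label{eq:patch}
R\big(\textstyle\sum\chi_\alpha g_\alpha\big)=\sum\chi_\alpha R(g_\alpha)+O(\eps).
\end{equation}
No bound on $R(g_\alpha)$ is needed here. The next lemma is a case of local flexibility \cite{BaH}.

\begin{lemma}\label{lem:jet}
Let $g_0,g_1$ be negatively curved metrics with the same $1$-jet along a compact submanifold. There is a cutoff $\chi$, equal to $1$ near the submanifold and supported arbitrarily close to it, such that the metrics $g_0+\tau\chi(g_1-g_0)$, $\tau\in[0,1]$, are negatively curved and $C^1$-close to $g_0$.
\end{lemma}

\begin{proof}
We have $g_1-g_0=O(d^2)$, where $d$ is the distance to the submanifold. Let $\chi$ be a slowly varying function of $\log d$. Then the $2$-jet of each of our metrics is close to a convex combination of the $2$-jets of $g_0$ and $g_1$.
\end{proof}

Wang and Zhu \cite{WZ} showed that a boundary of index at most one can be made convex. We need the following local version. Fix the function $\omega$ which vanishes for $x\le 0$ and has $\omega'(x)=e^{1-1/x}$ for $x>0$. Thus $\omega'(1)=1$ and $\omega''\ge\omega'$ on $[0,1]$.

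\begin{lemma}\label{lem:collar}
Let $K<-\kappa\le0$ on $M$. Suppose that along a compact set $Z\subset\D M$ at most one principal curvature is nonpositive. Then one can attach a thin collar near $Z$, keeping $K<-\kappa$, so that the boundary becomes strictly convex over $Z$, while elsewhere its second fundamental form decreases arbitrarily little. This can be done in compact families.
\end{lemma}

\begin{proof}
Let $\la_1\le\la_2\le\dots$ be the principal curvatures. Near $Z$ we have $\la_2\ge2c$ and $|\la_i|<L$. Put $B=\phi(\II)$, where $\phi$ is smooth and nonincreasing, equals $L$ on $(-\infty,c]$ and equals $c$ on $[2c,\infty)$. Then $\II+B>0$, and the product of any two eigenvalues of $\II+sB$ is nondecreasing in $s\ge0$.

Extend the metric past $\D M$ in the form $dq^2+g_q$ and add $2\delta\,\omega(q/\delta)\chi B$ for $q\le\delta$, where $\chi$ is a cutoff equal to $1$ on $Z$. Up to $O(\delta)$, the Gauss part does not increase, the Codazzi part changes by $O(e)$ with $e=\omega'(\chi+|d\chi|)$, and the mixed part changes by $-\chi\omega''B/\delta+O(e)$. Where $e$ is not small, $\chi\omega''$ is bounded below. Hence $K<-\kappa$ for small $\delta$. The new boundary is $q=\delta\chi_1$, with $\chi_1$ a cutoff equal to $1$ on the support of $\chi$. Its second fundamental form is $\II+\chi B+O(\delta)$.
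\end{proof}

We round corners by smoothed maxima and minima. A function with strictly convex zero level becomes strictly convex near that level after composition with $e^{Nx}-1$. A smoothed maximum of strictly convex functions is strictly convex. A smoothed minimum of two of them, $\beta_1$ and $\beta_2$, has positive Hessian on $\ker d(\beta_1-\beta_2)$, and so does its smoothed maximum with further strictly convex functions. Lemma \ref{lem:collar} therefore applies to their regular levels.

A boundary is {\em strictly $2$-convex} if $\la_1+\la_2>0$. For conformal completions across compact convex boundaries see \cite{PV}.

\begin{lemma}\label{lem:complete}
Let $O$ be a metrically complete orbifold with $K<-1/2$ and strictly $2$-convex, possibly noncompact, boundary. Then its interior has a complete metric with $K\le-1/3$.
\end{lemma}

\begin{proof}
Let $q$ be the distance to $\D O$. Near $\D O$ we have $\tr_\Pi\Hess q\le-c+C|dq|^2_\Pi$, with locally uniform constants. Put $s=q/w$, where $w>0$ and $\sqrt w$ is small in the fine $C^2$ topology. From $w\Hess s=\Hess q-2ds\odot dw-s\Hess w$ we get, for $s\le1$,
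$$
w\big(\tr_\Pi\Hess s-|ds|_\Pi^2\big)\le-c+C\big(|dw|^2/w+|\Hess w|\big)\le0,
$$
and also $|ds|\ge1$. Choose $\psi$ with $\psi(0)=0$, $\psi=1$ on $[1,\infty)$ and $\psi''\le-\psi'\le0$. Then $F=\psi(s)$ satisfies $\tr_\Pi\Hess F\le0$ and $|dF|\ge\psi'\ge1-F$. The metric $F^{-2}g$ is complete. By \eqref{eq:conf}, its curvature is
$$F^2K+F\tr_\Pi\Hess F-|dF|^2\le-F^2/2-(1-F)^2\le-1/3 .$$
\end{proof}

\section{Branched blocks}

Let $T$ be the tripod with legs $1,2,3$, and let $t$ be the distance to its center. The {\em folding} $b_i:T\to\R$ equals $-t$ on leg $i$ and $t$ on the other two legs.

A {\em chart of type} $k\in\{0,1,2\}$ is an open subset of $T^k\times\R^{3-k}$. Folding each tripod maps it to $\R^3$, with coordinates $(s_1,\dots,s_k,w)$. The sets $\{s_j=0\}$ are the {\em walls}; two walls meet in a {\em crossing line}. Near a wall, changes of charts must preserve its $T$-coordinate up to a permutation of the legs, and must act on the other coordinates independently of it. {\em All cutoff functions are chosen independent of the $T$-coordinate near each wall.}

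A function or metric is {\em admissible} for a folding if it is pulled back from a smooth one on $\R^3$ whose $s_j$-derivative is $\ge0$ along $\{s_j=0\}$, for each $j$. For a metric we also require the form
$$
g=\sum_j a_j^2\,ds_j^2+h,
$$
where $h$ involves only $dw$. All coefficients may depend on all coordinates. Where two different foldings of one tripod are both admissible, the $s_j$-derivative vanishes on the wall.

\begin{definition}\label{def:bb}
A {\em branched block} is a compact connected space $X$ with such charts and a metric that is locally admissible and negatively curved. Charts of type $0$ may be divided by rotations of odd order; the resulting {\em axes} are arcs disjoint from the walls.

In each chart, $X$ is cut out by {\em constraints} $\beta\le0$. These are strictly convex, admissible for the same folding as the metric, and have independent differentials on each stratum. A constraint is imposed either on the whole chart, or only on the open third leg of one tripod. In the second case the set $\{\beta=0\}$ in the corresponding wall is a {\em tip}, and we require:

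1. Near the tip, the metric is even in $s_j$ and the folding is $b_1$ or $b_2$.

2. Distinct tips are disjoint. At an {\em end} of a tip, that is, a point where another constraint vanishes, the chart has type $1$ and the gradients of the two constraints along the wall have nonnegative inner product.
\end{definition}

Thus a tip is a curve at which a wall stops. A {\em deformation} is a smooth one-parameter family of branched blocks, or of blocks. Fundamental groups are orbifold fundamental groups.

\begin{lemma}\label{lem:geod}
A branched block is locally {\rm CAT}$(-\kappa)$ as an orbispace, for some $\kappa>0$. Away from the tips, a geodesic folds to a smooth geodesic with locally finitely many reflections in walls. A closed geodesic meets the zero sets of constraints only at tips, and it avoids their ends.
\end{lemma}

\begin{proof}
Along smooth geodesics, admissibility gives $\ddot s_j\ge-C(|s_j|+|\dot s_j|)$. Hence $\{s_j\le0\}$ is locally convex. A chart of type $1$ consists of two copies of a manifold glued along this set. Reshetnyak's theorem \cite[II.11.1]{BH} and the first variation formula give the first two claims in this case. Reflection in $\{s_1=0\}$ preserves $\dot s_2$, so $\{s_2\le0\}$ is still convex after the first gluing, and we can glue again. At a reflection the derivative of an admissible function can only increase, so the constraints are strictly convex along geodesics. Near a tip, $X$ is obtained by gluing a convex subset of the third leg to the union of the other two, along a convex subset $U$ of the wall.

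It remains to exclude an end of a tip. Suppose that a geodesic passes through it, with unit directions $v$ in the third leg and $v'$ in the other two. Let $v_w,v'_w$ be their components along the wall. By first variation, $v_w+v'_w$ lies in the outward normal cone of $U$. By admissibility, $v_w$ lies in the tangent cone of $U$. So $|v'_w|\ge|v_w|$, and the normal component of $v'$ is no longer than that of $v$. Together with condition 2, this gives $d\beta(v)+d\beta(v')\ge0$ for the constraint $\beta$ imposed on the whole chart. But strict convexity forces both terms to be negative.
\end{proof}

In particular, an element of infinite order has a unique closed geodesic, and this geodesic depends continuously on $X$.

\section{Closed geodesics in general position}\label{sec:generic}

A geodesic is {\em regular} if it avoids tips, axes and crossing lines and is transverse to the walls.

\begin{prop}\label{prop:generic}
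Let $\alpha\in\pi_1(X)$ have infinite order. Then $X$ can be deformed so that the closed geodesic of $\alpha$ is a multiple of a simple regular closed geodesic.
\end{prop}

A geodesic can pass through a tip in a stable way, so we first flatten the tips. Fix a nonincreasing function $\la$ on $[0,\infty)$ with $\la'(0)<0$, with $\la''<0$ on $[0,1/4]$, and with $\la=0$ on $[1/2,\infty)$.

\begin{lemma}\label{lem:soft}
Let $\beta$ define a tip. Let $\chi$ be a cutoff on the wall, supported near the tip and away from its ends. For each $N$ and all small $\eps$, one can deform $X$ by enlarging the third leg within $\{t\le\eps\}$, so that its constraint becomes
$$\beta'=\beta-N\eps\,\chi\,\la(t/\eps)$$
up to an arbitrarily $C^2$-small error. The old leg is convex in the new one. The metric on the added part is arbitrarily $C^0$-close to the even one, and the upper curvature bound increases by $O(\eps)$.
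\end{lemma}

\begin{proof}
Write the even metric as $a^2dt^2+h_t$. Multiply $a$ by
$$\phi=1+(A\eta/\eps)\,\mu\,\omega(\beta'/\eta).$$
Here $\mu$ is a cutoff supported in $0<t<\eps$ and equal to $1$ on $\operatorname{supp}\chi\times[\eps/4,\eps/2]$, the constant $A$ is large, and $\eta$ is chosen last. The new boundary is $\beta'=\eta\mu_1$, where $\mu_1$ is a cutoff equal to $1$ on $\operatorname{supp}\mu$. These data are admissible across any second wall, because $\phi$ increases with $\beta'$. The metric is unchanged on the old leg. Put $P=(A/\eps)\mu\omega'$; below we omit terms that are $O(\eta)$.

On the slices $t={\rm const}$ we have $\Hess\beta'\ge c$ and $S=O(\eps)$. Since $\omega''\ge\omega'$,
$$\Hess_h\phi\ge (P/2\eta)(d\beta')^2+cP .$$
By \eqref{eq:slice}, the mixed part decreases by at least $cP/2$, the Codazzi part changes by $O(\eps P)$, and the Gauss part is unchanged. So $K$ increases by at most $O(\eps^2P)=O(\eps)$.

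For $t\le\eps/4$, the term $N\chi|\la''|\eps^{-1}dt^2$ of $\Hess\beta'$ absorbs the cross terms, so $\Hess\beta'\ge\Hess\beta-O(\eps)>0$. For $\eps/4\le t\le\eps/2$, the form $\Hess\beta'$ is positive on $\ker dt$, its cross terms are bounded, and its $dt^2$ term is $O(1/\eps)$. The factor $\phi$ adds $P|d\beta'|^2a^2dt^2$ to its restriction to the level sets. For large $A$ the boundary is therefore strictly convex.

The estimates hold uniformly when $N$ is decreased to $0$, and then when the boundary is moved back to $\beta=0$. This gives the deformation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Let $\ga$ be the closed geodesic of $\alpha$. It contains no arc of a tip or of an axis. Apply Lemma \ref{lem:soft} infinitely often, with $\chi=1$ near the points where $\ga$ meets tips and with $N=j$ at step $j$. Let $\eps_j\to0$ so fast that the curvature stays below a negative constant and the constraints $\beta_j$ converge in $C^2$ on the wall. We get branched blocks $X_j$ and a limit $X_\infty$.

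Near a tip, $X_\infty=Z\cup Y_\infty$. Here $Z$ is the union of the first two legs, and $Y_\infty$ is the completed union of the increasing convex third legs $Y_j$. So $X_\infty$ is locally CAT$(-\kappa)$. If $\eps_1$ is small, the geodesic of $\alpha$ in $X_\infty$ is close to the old one and meets tips only where $\chi=1$. The same holds after {\em perturbations}, by which we mean small admissible conformal changes supported away from the tips. We keep the name $\ga$ throughout.

\medskip
{\em Step 1: for almost every pair $x,x'$ in a small ball near $\ga$, the segment $[x,x']$ is regular.}

The unit vectors that are tangent to a wall, or based on a curve, form $3$-dimensional sets. By Lemma \ref{lem:geod}, away from the tips the geodesics through these vectors lie in countably many smooth $3$-parameter families, one for each itinerary. Pairs of points on them form a null set. This also handles segments contained in $Z$, and segments contained in some $Y_j$ miss the limit tip.

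It remains to consider a segment passing from $Y_\infty$ to $Z$ at a point $o$ of the limit tip. A point of $Y_\infty$ with $\eps_{j+1}<t\le\eps_j$ lies in $Y_j$, and there $\beta_j(t,w)\ge\beta_j(0,w)+cjt$. So its distance from $o$ is at least $c'jt$. Hence, under rescaling at $o$, the leg $Y_\infty$ collapses into the wall. The segment converges to a line in the tangent cone of $Z$, which is $\R^3$ or $T\times\R^2$. One half of this line lies in the wall, hence so does the other. As the wall is totally geodesic, the endpoint in $Z$ lies in $\{t=0\}$, a null set.

\medskip
{\em Step 2: removing overlaps.}

Choose points of $\ga$, off the tips and axes, that cut it into arcs short enough for Step 1. Near those that lie on walls, multiply the metric by $\exp(\eps\chi\sum s_j)$. This makes the walls strictly convex there, so that they contain no arc of $\ga$. We can now move the points off the walls and off transverse self-intersections of $\ga$.

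Put a small transverse disc at each point. Call two passages of $\ga$ through the discs equivalent if they have the same tangent line. Inequivalent passages stay inequivalent under small perturbations. After a perturbation we may thus assume that the relation does not change under further ones.

Let $E$ be the number of classes. For each class choose a small ball that meets $\ga$ only in the common segment of that class, and two transverse discs, its {\em ports}, on either side of it. Choose a $4$-parameter perturbation in the ball such that the parameters are local coordinates for the exit position and direction. This is possible because the normal gradient of the conformal factor is an arbitrary forcing term in the Jacobi equation.

The arcs of $\ga$ outside the balls are unperturbed geodesics. Their directions at the ports are Lipschitz functions of their endpoints. So the total parameter $\tau\in\R^{4E}$ is a Lipschitz function of the vector in $\R^{4E}$ of positions of $\ga$ on the $2E$ ports. For almost every small $\tau$, these positions therefore avoid any prescribed null set.

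The two ports of an arc are distinct, since the arcs are short and the isotropy has odd order. Sliding endpoints along arcs is bi-Lipschitz, so by Step 1 the positions for which some arc is irregular form a null set. A given direction has only countably many regular continuations. Hence the positions for which two regular arcs leave one port in the same direction and arrive at different ports also form a null set. Avoiding both sets, we find that each port is joined to exactly one other port. So $\ga$ is a multiple of a regular closed geodesic $\ga_0$ that passes through each ball once.

\medskip
{\em Step 3: removing self-intersections.}

Regularity is an open condition. Repeat the last argument with a single ball, regarding the rest of $\ga_0$ as one arc. If a nearby arc meets itself at $x$, it extends the geodesic loop at $x$ in one of finitely many homotopy classes. Such arcs depend in a Lipschitz way on the three coordinates of $x$, so they form a null set in $\R^4$. Thus we can make $\ga_0$ simple.

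Finally, for large $j$ the space $X_j$ agrees with $X_\infty$ near $\ga_0$ and near the supports of all the perturbations. The perturbed $X_j$ is the required deformation.
\end{proof}

\section{Attaching a fin}\label{sec:fin}

\begin{lemma}\label{lem:twist}
A negatively curved metric on a $3$-manifold can be deformed near an interior part of a geodesic segment, keeping $K<0$ and the segment geodesic, so that parallel transport along the segment changes by any prescribed rotation.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:jet} in Fermi coordinates, we may assume that near a subsegment the metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$. Put $\varrho=\sqrt{r^2+\delta^2}$, and let $\chi$ be a rotationally symmetric cutoff that depends only on $z$ for small $r$. Multiply the first two terms by $\exp(2\eps\chi\varrho^{1/2})$ and the last by $\exp(2\eps\chi\varrho^{5/4})$. For small $r$, the parts \eqref{eq:slice} for the slices $z={\rm const}$ are respectively
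$$
\le-\tfrac12-c\eps\chi\varrho^{-3/2},\qquad O(\eps|\chi'|\varrho^{-1/2}),\qquad\le-\tfrac12-c\eps\chi\varrho^{-3/4}.
$$
Elsewhere the change is $C^2$-small. So $K<0$ for a small $\eps$ independent of $\delta$.

Where $\chi=1$, replace $d\theta$ by $d\theta+\tau(z)\chi_1(r/\delta)dz$, with $\tau$ compactly supported and $\chi_1$ a cutoff equal to $1$ near $0$. This changes the Gauss and mixed parts by $O(1)$ and the Codazzi part by $O(1/\delta)$. Since $\delta^{-3/2}\delta^{-3/4}\gg\delta^{-2}$, we keep $K<0$ for small $\delta$. Parallel transport is rotated by $\pm\int\tau$.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $\ga$ be a simple regular closed geodesic. After a deformation, a neighborhood of $\ga$ has the metric $dx^2+\cosh^2x\,g_U$, with $x$ defined up to sign. Here $U$ is a hyperbolic annulus
$$U_0=(du^2+\cosh^2u\,dz^2),\qquad z\in\R/L\Z,$$
with hyperbolic half-discs attached along disjoint geodesic arcs $\ell_i$ that cross $\ga=\{u=0\}$.
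\end{lemma}

\begin{proof}
As in Step 2, make the walls strictly convex where $\ga$ crosses them. At each crossing point $o$, work in the folded chart. Lemma \ref{lem:jet}, applied in normal coordinates, makes the metric hyperbolic near $o$. It preserves the geodesics through $o$ and the strict convexity of the wall.

In Klein coordinates the convex side of the wall is $x_3\le-q(x_1,x_2)$, with $q$ strictly convex and minimal at $o$. Replace $q$ by $\vartheta(q)$, where $\vartheta$ is convex, vanishes near $0$, and equals $q-\eta$ for $q\ge2\eta$. For small $\eta$, the constant $\eta$ can be cut off farther out without losing convexity. The wall is now a hyperbolic plane near $o$, and $\ga$ is still a geodesic.

To restore admissible charts, take $s$ to be the signed distance in the region where we made changes, and interpolate to the old $s$ around it. There the old $\D_sa$ is positive, so adding a compactly supported multiple of $s^2$ gives $\D_sa\ge0$ everywhere. Take $w$ constant on the gradient lines of $s$.

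The sheets traversed by $\ga$ now form a smooth manifold near $\ga$. By Lemma \ref{lem:twist}, we can arrange a parallel unit normal field along $\ga$ which, at each crossing, lies in a plane containing $\ga'$ and the normal of the wall. Apply Lemma \ref{lem:jet} in Fermi coordinates to make the metric hyperbolic near $\ga$. This changes nothing near the crossings. The parallel field spans $U_0$, and the walls are orthogonal to $U_0$.
\end{proof}

We now regard the two sides $\pm x\ge0$ as legs $1$ and $2$ of a new tripod, and add a third leg, the {\em fin}, with coordinate $y\ge0$. Then $U$ is a new wall and the $\ell_i$ are crossing lines. Near $\ell_i$ we use the Fermi coordinates $(t,\ell)$ of $U$, adjusting the chart of the old wall symmetrically.

\medskip
{\em The shape of the fin.} On $U_0$ put $v=|\sinh u|$. Near $\ell_i$, with $t$ signed on $U_0$, we have
$$\sinh u=\cos\theta\sinh t+\sin\theta\cosh t\sinh\ell,\qquad 0<\theta\le\pi/2.$$
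On the attached half-disc, where $t\ge0$, let $v$ be a smoothed maximum of $\sinh t$ and the two functions $\cos\theta\sinh t\pm\sin\theta\cosh t\sinh\ell$. Each of these three functions $f$ satisfies $\Hess f=fg_U$. So for small $r_0$ the set $\{v\le r_0\}$ is compact, and $v$ is strictly convex and admissible where $v\ge r_0/2$.

Let $\chi$ be a cutoff on $U$, equal to $1$ near $\ga$ and supported in $\{v<r_0/2\}$. Choose a small $r_1$ with $\chi=1$ on $U_0\cap\{v\le2r_1\}$. Let $W(y)$ be nonincreasing, with $W(0)=r_0$, with $W''<0$ and $W>r_0/2$ on $[0,1]$, and with $W=r_1$ on $[2,\infty)$. The fin is $\{v\le W(y)\}$.

Over each half-disc we also impose $y+y^2+d^2\le1/2$, where $d$ is the distance in $U$ to $\ga\cap\ell_i$. This stops the old walls at new tips below $y=1/2$. At the ends of these tips, the two constraints have $\ell$-derivatives of the same sign and nonnegative $y$-derivatives. So condition 2 of Definition \ref{def:bb} holds.

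\medskip
{\em The metric.} Let $\eps\ll r_1$. Choose $f(y)$ equal to $\cosh y$ for $y\le\eps^2$, with $f''\ge\eps^{3/2}$ and $0\le f'\le10\eps^{3/2}$ on $[0,5]$. For $\tau\in[0,1]$, give the fin the metric
$$
dy^2+F^2g_U,\qquad F=f(y)-\tau\eps\chi y .
$$
On $X$, replace $\cosh x$ by $\cosh x+\tau\eps\chi|x|$, cutting off the new term at a fixed distance from $U$. On each side this is a $C^2$-small change. The result is admissible for the folding $b_3$, and it is even near all the new tips. In the fin the Gauss part is close to $-1$, the Codazzi part is $O(\eps)$, and the mixed part is at most $-\eps^{3/2}/2$. So $K<0$.

For $y\ge2$, $F$ depends only on $y$. On $[2,3]$, replace $dy^2$ by $\phi^2dy^2$, where $\phi=1+\sigma(y)(\cosh u-1)$ and $\sigma$ increases from $0$ to $1$. The mixed part becomes
$$-\frac{\Hess\phi}{\phi}-\frac{F''}{F\phi^2}+\frac{F'\,\D_y\phi}{F\phi^3},$$
and the last term is at most $Cr_1^2\eps^{3/2}$. On $[3,4]$, change the coefficient $F^2$ of $du^2$ to $1$; this change is $O(\eps)$ in $C^2$. It affects the mixed part only in the $u$-direction, where that part is close to $-1$. In both stages the Gauss and Codazzi estimates persist, so $K<0$.

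The side $v=W(y)$ is strictly convex for $y\le1$ and for $y\ge4$. In between, its second fundamental form is positive in the $z$-direction, and we make it strictly convex by Lemma \ref{lem:collar}. For $y\ge5$ the fin is
\begin{equation}\label{eq:end}
du^2+\cosh^2u\;g_D,\qquad g_D=dy^2+F(y)^2dz^2,\qquad|\sinh u|\le r_1 .
\end{equation}
This warped product \cite{BO} is negatively curved, with strictly convex sides, for every continuation of $F$ with $F''/F>0$. We end it in two ways.

\medskip
{\em Open fin.} Continue $F$ as a positive, eventually increasing function, and cut far out by the strictly convex function $F(y)\cosh u$. We obtain a deformation $X^\tau$ of branched blocks with fundamental group $\pi_1(X)$. The space $X^0$ contains $X$ unchanged. In $X^1$ we have $F'(5)<0$.

\medskip
{\em Closed fin.} For $\tau=1$ and any large odd $m$, continue $F$ to a decreasing function that is a multiple of $\sinh(\mu(y_m-y))$ near its zero $y_m$, with $F'(y_m)=-2\pi/(mL)$. Then $D$ is a disc with a cone point of order $m$. We obtain a branched block $X(m)$ with one new axis, and
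$$\pi_1(X(m))=\pi_1(X)/\<\!\<\ga^m\>\!\>.$$

\section{Thickening}\label{sec:thick}

\begin{prop}\label{prop:thick}
A branched block $X$ has a {\em thickening} $M(X)$, which is a $6$-dimensional block with the same fundamental group and with one singular component, of the same order, for each axis. Moreover:

1. A deformation of $X$ gives a deformation of $M(X)$.

2. In the notation of Section \ref{sec:fin}, $M(X)$ deforms to a block contained in $M(X^0)$.

3. Over the region \eqref{eq:end}, the thickening is a warped product $B\times_\Phi D$, where the ball $B$ and the function $\Phi$ do not depend on $F$. Closing $D$ turns $M(X^1)$ into $M(X(m))$.
\end{prop}

\begin{proof}
The thickness $r$ will tend to $0$. Put $\delta=r^3$. Constants are independent of $r$, and all estimates are made within distance $2r$ of $X$.

\medskip
{\em Step 1: the surface $\Si$.}

Attach a Euclidean half-plane to each of the three lines in $T$. This gives a cone of angle $3\pi$. Smooth its apex inside the $\delta$-disc, with rotational symmetry and $-C\delta^{-2}\le K\le0$, to get a surface $\Si$. Let $d$ be the distance to its center. Outside the disc, let $\nu$ be the distance to $T$.

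Each folding extends, up to $O(\delta)$, to a Busemann function $b$ of $\Si$. In horocyclic coordinates $g_\Si=db^2+\psi^2d\vartheta^2$ with $\D_b^2\psi\ge0$. Put $k=\D_b\log\psi$. The gradient lines of $b$ start out parallel and are straight outside the disc. Hence
\begin{equation}\label{eq:sigma}
k\ge0,\qquad k|b|\le C,\qquad\<db,d\nu\>\ge0\ \text{ for }\nu\ge\delta .
\end{equation}
For the same reason, along each leg $b=\pm t+O(r)$ and $db=\pm dt+O(r/t)$.

\medskip
{\em Step 2: the ambient manifold.}

Over each wall, the signed coordinate $\nu$ along a leg takes values in the flat line bundle $\mathcal L$ given by the sign of the permutations of the legs. Embed these bundles in the trivial bundle $\R^3$, orthogonally to each other along the crossing lines. There is no obstruction, because the crossing lines are $1$-dimensional, the walls are $2$-dimensional and $S^2$ is simply connected. For the same reason, a given choice extends when a fin is added. We carry this choice along all deformations.

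Choose an orthogonal connection $\nabla$ on $X\times\R^3$ which, near each wall, preserves $\mathcal L$ and is pulled back from the wall. Take it trivial near the axes and over the region \eqref{eq:end} of the newest fin. Over each wall replace $T\times\mathcal L$ by $\Si$. This gives a smooth $6$-orbifold with charts in $\Si^k\times\R^{3-k}\times\R^{3-k}$. Beyond a tip we will use only one flat half-plane of $\Si$ (Step 6), and we identify it with a part of the unmodified bundle. Cutoff functions on $X$ lift to smooth functions with bounded $C^2$ norm.

In each chart put
$$
G_\alpha=\sum_ja_j^2\,g_{\Si_j}+h+|\nabla\xi|^2,
$$
where the coefficients are evaluated at $s_j=b_j$, the Busemann function on $\Si_j$, and $\xi$ is the remaining fiber coordinate. The last term is measured by a fixed fiber metric which, near the walls, is $a_j^2$ on $\mathcal L_j$ and is standard on the complement.

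On overlaps the $G_\alpha$ are $O(r)$-close in $C^1$. Away from a wall this follows from Step 1. Where two foldings of one tripod are used, the $s$-derivatives of the coefficients are $O(|s|)$, which compensates for the error $O(r/t)$ in $db$. The lifts of a constraint are close in the same way. Put $G=\sum\chi_\alpha G_\alpha$ for a partition of unity $\chi_\alpha$.

\medskip
{\em Step 3: the curvature of $G_\alpha$.}

Call {\em horizontal} the directions orthogonal to the fibers of the map to $(s,w)$, and {\em vertical} those tangent to the fibers. Without its last term, $G_\alpha=g+\sum f_j^2d\vartheta_j^2$ with $f_j=a_j\psi_j$. The curvature operator of this metric is block diagonal. Its blocks are the curvature of $g$, the forms $-\Hess f_j/f_j$, and the number $-\<d\log f_1,d\log f_2\>$. We compute
$$
\frac{\Hess f_j}{f_j}=\frac{\Hess a_j}{a_j}+\frac{\D_b^2\psi_j}{\psi_j}\,ds_j^2+\frac{k_j}{2a_j^2}\,\D_{s_j}g,
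$$
$$
\<d\log f_1,d\log f_2\>=\<d\log a_1,d\log a_2\>+\frac{k_1}{a_1^2}\D_{s_1}\log a_2+\frac{k_2}{a_2^2}\D_{s_2}\log a_1 .
$$
Admissibility gives $\D_{s_j}g\ge-C|s_j|$. By \eqref{eq:sigma}, both expressions are bounded below. The term $|\nabla\xi|^2$ adds a bounded tensor whose horizontal part is $O(r)$. Thus $R(G_\alpha)$ is the sum of a tensor with nonpositive sectional curvature and a bounded tensor whose curvature on horizontal planes is at most $-\kappa<0$.

\medskip
{\em Step 4: negative curvature.}

Extend $\nu^2$ over the $\delta$-disc with bounded Hessian. For large $C$, the function $\nu^2+C\delta\sqrt{\delta^2+d^2}$ is convex on $\Si$. Let $\rho_\alpha$ be the sum of these functions over the factors $\Si_j$, plus the standard $|\xi|^2$. On overlaps the $\rho_\alpha$ are $O(\delta)$-close in $C^1$. Let $\zeta$ be a convex function with $\zeta(d)=d^2$ for $d\le\sqrt r$ and $\zeta'\le3\sqrt r$. Put
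$$
P_\alpha=\rho_\alpha+\sum_j\zeta(d_j),\qquad\rho=\sum\chi_\alpha\rho_\alpha,\qquad P=\sum\chi_\alpha P_\alpha .
$$
Then $P_\alpha=O(\sqrt r)$ in $C^1$, and for unit vectors $V$
\begin{equation}\label{eq:P}
\Hess P_\alpha(V,V)\ge c\,|V^{\rm vert}|^2-O(\sqrt r).
\end{equation}
Indeed, for $d\le\sqrt r$ we have $\Hess\zeta(d)\ge2g_\Si$. For $d\ge\sqrt r$ the vertical direction in $\Si$ is within $O(\sqrt r)$ of $\D_\nu$. By Step 3 and formulas \eqref{eq:conf}, \eqref{eq:patch}, \eqref{eq:P}, the metric $e^{2\la P}G$ has $K\le-\kappa/2$ for a large constant $\la$ and all small $r$.

\medskip
{\em Step 5: the boundary away from the tips.}

We impose $\rho\le r^2$. On the level $\rho=r^2$, the norm $|d\rho|$ is comparable to $r$, and we claim that $\Hess_G\rho\ge-Cr^2$. In a chart, the cross terms are $O(r)$-multiples of $d\nu_j$ or $\nabla\xi$, up to $O(\delta)$. They are absorbed by the terms $2d\nu_j^2$ and $2|\nabla\xi|^2$ of the Hessian. The only other terms which need not be $O(r^2)$ are $\frac12\<db_j,d\rho\>\D_{s_j}G_\alpha$. By Step 1, we have $\<db_j,d\rho\>\ge-C\delta$ and $|b_j\<db_j,d\rho\>|\le Cr^2$. So these terms are at least $-Cr^2$, by admissibility. Patching changes the Hessian by $O(r)|d\rho|$, which proves the claim.

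Since $\<d\zeta,d\nu\>\ge0$, we also have $\<dP,d\rho\>\ge cr^2$. By \eqref{eq:conf}, the level is strictly convex for $e^{2\la P}G$ when $\la$ is large.

The lift $\beta_\alpha$ of a constraint has positive horizontal Hessian. Its other entries are bounded, except for the diagonal entries $k_ja_j^{-2}\D_{s_j}\beta+O(1)$, which are bounded below. So $\sum\chi_\alpha\beta_\alpha+\La P$ is uniformly strictly convex for a large constant $\La$. We impose that it be $\le0$.

\medskip
{\em Step 6: the tips.}

In the half-plane of $\Si$ bounded by legs $1$ and $2$, take the line $\nu=2\delta$. Let $y$ be the signed distance to it, positive toward the center. This function is convex, and $\{y\le0\}$ is a flat half-plane. As in Step 1, $|y|\Hess y$ is bounded, $y$ is close to $t$ along leg $3$, and $\<dy,d\nu\>\ge0$ for $\nu\ge\delta$ in the other two half-planes. Let $x$ be the distance to the line of symmetry of $\Si$ containing leg $3$.

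Near a tip, lift its constraint $\beta(s,w)$ to
$$\tilde\beta=\beta(y,w)+\La(P+x^2).$$
This is strictly convex near the tip by the argument of Step 5. The direction $\ker dy$ is controlled by $P$ near the center and along leg $3$, and by $x^2$ along legs $1$ and $2$. Along leg $3$ we patch $\tilde\beta$ with the previous lift.

Choose cutoffs $\chi',\chi''$ supported in this neighborhood, with $\chi'=1$ near the tip and $\chi''=1$ on $\operatorname{supp}\chi'$. Impose
\begin{equation}\label{eq:tip}
\min\big(\tilde\beta,\ y-2r(1-\chi')\big)\le0 .
\end{equation}
Where $\chi'=0$, this restricts only leg $3$. Just beyond the tip, it confines us to the half-plane $y\le0$, as promised in Step 2.

Near the tip $\D_sg=O(|s|)$, so the hypersurface $y=2r(1-\chi')$ has second fundamental form at least $-O(\sqrt r)$. Let $y_+$ be a smooth convex function of $y$ that vanishes for $y\le-\delta$ and has slope $1$ for $y\ge0$. Multiply the metric by $\exp(2\eps\chi''y_+)$, where $\eps$ is a small constant. By \eqref{eq:conf}, the hypersurface becomes strictly convex for small $r$. Since $\Hess(\chi''y_+)\ge-C$, the curvature stays negative, and the lifted constraints stay strictly convex. Since $\<d(\chi''y_+),d\rho\>\ge-Cr^2$, the level $\rho=r^2$ also stays strictly convex.

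At a boundary point, all the vanishing constraints decrease if we move inward along the stratum of $X$ and slightly toward the line $y=0$ or the zero section. At most one of them has the form \eqref{eq:tip}. So we can round the corners and apply Lemma \ref{lem:collar} near the tips. The result is a block $M(X)$.

Locally, $M(X)$ is the corresponding piece of $X$, with each tripod replaced by a regular neighborhood in $\Si$, times a ball. Near a tip it is the union of two such pieces, meeting over the wall. So collapsing $\Si$ to $T$ and forgetting $\xi$ gives a homotopy equivalence respecting the isotropy.

\medskip
{\em Step 7: the three additional claims.}

All estimates are uniform in compact families. Two choices of connections, cutoffs and constants are joined by first decreasing $r$, the rounding and the collar widths, and then interpolating. This proves 1.

In $X^0$ the metric is even along the whole new wall. So we can use the foldings $b_1,b_2$ there, and take $\chi'=1$ on a thin neighborhood of this wall. Imposing $y\le2r(1-\chi')$ in place of \eqref{eq:tip} defines a block $M'\subset M(X^0)$. Along the new wall, $M'$ uses only the flat half-plane, on which $b_1$ and $b_2$ are affine. Hence $M'$ is a domain in the ambient orbifold of $X$, and its local metrics are $O(r)$-close in $C^1$ to those of $X$. Interpolate linearly to the data $G,\rho,P$ of $X$; the estimates of Steps 4--6 persist. Then decrease $\chi'$ to $0$, and finally $\chi''$. This deforms $M'$ to $M(X)$ and proves 2.

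Over \eqref{eq:end} we have $P=\rho=|\xi|^2$. The metric is $g_B+\Phi^2g_D$, where $B$ is a ball in the variables $(u,\xi)$ and $\Phi=e^{\la|\xi|^2}\cosh u$. Negative curvature implies $K_B<0$ and $\Hess\Phi>0$. So this metric is negatively curved for every negatively curved $D$. The convexity of $\D B\times D$ does not depend on $D$. This proves 3.
\end{proof}

\section{Closing fins inside a cusp}\label{sec:tele}

For a block $(M,h)$, the metric $dt^2+e^{2t}h$ on $\R\times M$ has $K\le-1$. Its boundary has one zero principal curvature, and the others are positive. A {\em telescope ending in} $M$ is an orbifold with $K<-1/2$ and strictly $2$-convex boundary, which is the union of a compact set and such a warped product $(-\infty,t_0]\times M$.

We write $M\rightsquigarrow M'$ if every telescope ending in $M$ can be changed, below any given level, into one ending in $M'$. The new telescope is required to retract onto $M'$, inducing the natural homomorphism $\pi_1(M)\to\pi_1(M')$. This relation is transitive.

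\begin{lemma}\label{lem:moves}
If $M'$ is a deformation of $M$, or if $M\subset M'$ are blocks of the same dimension, then $M\rightsquigarrow M'$. Every block is the end of a telescope.
\end{lemma}

\begin{proof}
Regard a deformation as a path of metrics $h_t$ on a fixed orbifold, and traverse it with speed and acceleration at most $\eps$. For $dt^2+e^{2t}h_t$, the parts \eqref{eq:slice} are
$$e^{-2t}K_{h_t}-1+O(\eps),\qquad O(\eps e^{-t}),\qquad-1+O(\eps).$$
Since $K_{h_t}\le-c$, we have $K<-1/2$ for small $\eps$, independently of the level. The principal curvatures of the boundary are $0$ and those of the slices.

For an inclusion, we may enlarge $M'$ slightly so that $M$ lies in its interior. Use the slices $M$ above a level $t_1$ and $M'$ below it. The horizontal face at $t=t_1$ is strictly convex. Round its two edges through hypersurfaces parallel to $\D M$ and $\D M'$. On the rounded parts, the second fundamental form is positive on vectors tangent to the slices. So Lemma \ref{lem:collar} makes these parts strictly convex, and keeps the rest strictly $2$-convex. Taking $M$ empty proves the last claim.
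\end{proof}

\begin{lemma}\label{lem:close}
Given a telescope ending in $M(X^1)$ and a level, for all large odd $m$ the telescope can be changed below that level into one ending in $M(X(m))$.
\end{lemma}

\begin{proof}
The function $\Phi$ is strictly convex with minimum $1$, so $|d\Phi|^2\ge c(\Phi-1)$. By Lemma \ref{lem:moves}, we may lengthen the open fin and deform $F$ for $y\ge5$. Arrange that $F$ has its minimum at a point $y_0>5+\max\Phi$, and that $|F'|/F\le c(y_0-y)/2$ on $[y_0-\max\Phi,y_0]$.

Let $M^\eta$ be obtained by cutting the fin at $y+\Phi-1=y_0+\eta$ and rounding the edge. On vectors tangent to the cut,
$$
\Hess(y+\Phi)=\Hess_B\Phi+\frac{2\,d\Phi^2}{\Phi}+\Phi|d\Phi|^2dy^2+\Big(\frac{F'}F+\Phi|d\Phi|^2\Big)F^2dz^2 .
$$
So $M^\eta$ is a block for each $\eta>0$, and this family of negatively curved metrics extends smoothly to $\eta=0$. Start with large $\eta$ and decrease it. By the proof of Lemma \ref{lem:moves}, there is a level $t_1$, {\em independent of} $\eta$, such that the slices equal $M^\eta$ from the level $t_1+1$ down.

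Fix a function $q(y)$ supported in $(5,y_0+1)$, with $q'=1$ near $y_0$. For small $\eta$, the function $F-\sqrt\eta\,q$ is strictly convex and has negative derivative on $[5,y_0+2\eta]$. For all large $m$, continue it from this interval to a function $F_m$ that closes the fin with a cone point of order $m$. We can keep $F_m$ bounded in $C^2$ and bounded away from $0$ on $[5,y_0+1]$, uniformly in $\eta$ and $m$.

For $t\le t_1$, take as the slice $M(X(m))$ with the warping function
$$F_m+\sigma(t)\sqrt\eta\,q,$$
where $\sigma=1$ for $t\ge t_1-1$ and $\sigma=0$ for $t\le t_1-2$. The range $[t_1-2,t_1]$ is fixed. So the total metric is an $O(\sqrt\eta)$ perturbation, in $C^2$, of a warped product with $K\le-1$. For small $\eta$ it has $K<-1/2$. All these slices have strictly convex boundary, and the slice at $t_1$ contains $M^\eta$ isometrically. Join the two parts at $t_1$ as in the proof of Lemma \ref{lem:moves}.
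\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Two rotations of order $p$ of hyperbolic $3$-space with distant axes generate a convex cocompact group $\Ga_0\cong\Z/p*\Z/p$. Let $X_0$ be a compact neighborhood of its convex core with smooth strictly convex boundary. It is a branched block with two axes and no walls. Choose a telescope $O_0$ ending in $M(X_0)$, and enumerate the elements of $\Ga_0$ as $\alpha_1,\alpha_2,\dots$.

Suppose that $O_{i-1}$ ends in $M(X_{i-1})$, where $\pi_1(X_{i-1})$ is a quotient of $\Ga_0$. If $\alpha_i$ has finite order in this quotient, change nothing. Otherwise, deform $X_{i-1}$ by Proposition \ref{prop:generic} and Lemma \ref{lem:normal} to a branched block $X$, and attach a fin along the resulting simple geodesic. Proposition \ref{prop:thick} and Lemma \ref{lem:moves} give
$$
M(X_{i-1})\rightsquigarrow M(X)\rightsquigarrow M(X^0)\rightsquigarrow M(X^1).
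$$
Now apply Lemma \ref{lem:close} with $m$ a power of $p$, and put $X_i=X(m)$. We get a telescope $O_i$ ending in $M(X_i)$, and $\alpha_i$ has finite order in $\pi_1(X_i)$. We make all these changes below the level $-i$ and below the earlier changes.

The $O_i$ stabilize above each level. Their limit $O$ is a metrically complete $7$-orbifold with $K<-1/2$ and strictly $2$-convex boundary. Its fundamental group $\Ga=\varinjlim\pi_1(X_i)$ is a torsion quotient of $\Ga_0$. By Lemma \ref{lem:complete} and rescaling, the interior of $O$ has a complete metric with $K\le-1$. A complete nonpositively curved orbifold is developable \cite[III.$\mathcal G$.2.15]{BH}. So $\Ga$ acts faithfully, properly and isometrically on a $7$-dimensional Hadamard manifold $H$ with $K\le-1$.

Every element of $\Ga$ has finite order and hence fixes a point. The isotropy groups are cyclic $p$-groups, so $\Ga$ is a $p$-group. If $\Ga$ were finite, it would have a global fixed point. Since fixed sets are connected, the singular locus of $O$ would then be connected. But the two axes of $X_0$ give distinct singular components of every slice, and hence of $O$. So $\Ga$ is infinite.

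For $n>7$, replace $H$ by the warped product $\R\times_{\cosh}H$ \cite{BO}, repeating this $n-7$ times. \qed

\end{document}
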